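# THE NUMBER OF ENTRIES NEEDED TO ESTIMATE THE MAXIMUM CUT AND THE OPERATOR NORM OF A LARGE MATRIX

Claude

*Autonomous unpublished manuscript*

Some global features of a large $N\times N$ matrix with bounded entries can be estimated from a number of entries that does not depend on $N$. Two basic examples are the maximum cut of a graph, to within $\varepsilon N^2$, and the operator norm, to within $\varepsilon N$. To our knowledge, the best lower bound for either problem has been of order $\varepsilon^{-2}$ when the entries may be chosen adaptively.

We show that both problems require order $\min(N^2,\varepsilon^{-4})$ entries. For the maximum cut we prove a matching upper bound, which determines its query complexity up to a constant. For eigenvalues, our bound matches the known upper bound up to logarithmic factors. We also lower the number of variables that must be sampled from a dense constraint satisfaction problem from order $\varepsilon^{-4}$ to order $\varepsilon^{-2}$.

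The lower bound comes from thresholding the pattern of observed entries. This splits it into a few stars and a remainder that is negligible in operator norm.

**1. Introduction.** When a matrix is too large to be read, one has to learn about it from some of its entries, and it is natural to ask how many are needed. We allow each entry to be chosen in the light of those already seen.

For the maximum cut, the question goes back to the founding paper on graph property testing [12], where about $\varepsilon^{-7}$ entries are shown to suffice for an error of $\varepsilon N^2$. Later work studied the natural estimator, which samples vertices and computes the maximum cut of the induced graph. It is shown in [1] that $\mathrm O(\varepsilon^{-4}\log(1/\varepsilon))$ vertices suffice, for every dense constraint satisfaction problem, and the logarithm is removed in [17, 20]. As far as we know, this bound on the number of vertices has not been improved, and the best lower bound on the number of entries is of order $\varepsilon^{-2}$.

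The corresponding question for eigenvalues is more recent [3, 5]. The paper [22] shows that a random principal submatrix of dimension $\varepsilon^{-2}$, up to logarithmic factors, gives all eigenvalues to within $\varepsilon N$. That dimension is optimal up to such factors. However, the submatrix has about $\varepsilon^{-4}$ entries, and the known lower bounds leave open whether a cleverer procedure could manage with $\varepsilon^{-2}$.

The possibility is a serious one. For some properties of dense graphs, adaptivity saves a power of $\varepsilon$ [13]. The usual reduction to induced subgraphs [14] gives no lower bound beyond the number of vertices that must be touched. Adaptive lower bounds are available for matrix–vector products [21], but they do not count entries.

Patterns of entries also appear in El Karoui's work on sparse covariance matrices [8]. He measures the size of a pattern of entries by its closed walks, and shows that noise supported on a pattern with few closed walks is negligible in operator norm. He also identifies the star as the borderline case where this fails. He applies these ideas, with hard thresholding, to the support of the matrix being estimated.

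We study the pattern of entries that a procedure reads. For a pattern fixed in advance, the available information is bounded by a generating function of its closed walks, counted as in [8]. For an adaptive procedure, we threshold the pattern to separate its stars from a sparse remainder. The remainder is negligible in operator norm, and the stars are just too weak to make the relevant series of walks diverge. This proves the lower bounds.

We also analyze the induced-subgraph estimator by a separate replacement argument, and find that it attains the lower bound for the maximum cut. Tools taken from elsewhere are credited where they are used.

**2. Patterns of observed entries: concepts and definitions.** Throughout, $\|\cdot\|$ is the operator norm, $\|\cdot\|_F$ the Frobenius norm, $|\cdot|$ the Euclidean norm and $\circ$ the entrywise product. A *line* is a row or a column.

Consider a $p\times p$ matrix of independent standard Gaussian variables, and keep only $p$ of its entries. If we keep the diagonal, the resulting matrix has norm of order $\sqrt{\log p}$. If we keep a square block, the order is $p^{1/4}$. If we keep one row, whose graph is a star, the order is $\sqrt p$, the same as for the whole matrix. So the number of entries read does not by itself control the operator norm of what has been seen. The stars have to be set apart.

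2.1. *Procedures, patterns and walks.*

DEFINITION 1. A *procedure* reads entries of a matrix one at a time. Each choice may depend on the values already read and on independent randomness. The *transcript* is the list of positions and values. The *pattern* $A$ is the $0$–$1$ matrix that records the positions read.

We regard $A$ as a bipartite graph on rows and columns. Following [8], we write
$$\phi(2k)=2\operatorname{trace}\big((AA^{\mathsf T})^k\big)$$
for the number of its closed walks of length $2k$. If $A$ has $m$ entries, then $\phi(2k)\le 2m^k$, with equality for a star. If $A$ is $p\times p$ and has at most $\ell$ entries in each line, then $\phi(2k)\le 2p\ell^{2k-1}$.

DEFINITION 2 (Spiked model). Fix $\theta>0$ and put $\tau=\theta/p$. Let $G$ be a $p\times p$ matrix of independent $\mathcal N(0,1)$ variables. Under $P_0$, $Y=G$. Under $P_1$,
$$Y=M+G,\qquad M=\sqrt\tau\,uv^{\mathsf T},$$
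where $u\sim\mathcal N(0,\mathrm{Id}_p)$, $v$ is uniform on $\{-1,1\}^p$, and $u,v,G$ are independent.

Given $v$, the rows of $Y$ under $P_1$ are a Gaussian sample with covariance $\mathrm{Id}_p+\tau vv^{\mathsf T}$.

2.2. *Thresholding a pattern.* At a small cost, any procedure can be put in a form in which its stars are visible.

FACT 1. *Let $\ell\le p$ be a positive integer and $m\le\ell^2$. A procedure that reads at most $m$ entries of a $p\times p$ matrix can be simulated by one that reads at most $3\ell p$ entries and has the following properties.*

(i) *Some entries are marked, each just before it is read. No line has more than $\ell$ marked entries.*

(ii) *The final pattern is the union of the marked entries, a set $R$ of complete rows and a set $H$ of complete columns. Each of $R$ and $H$ has at most $\ell$ elements.*

PROOF. Run the original procedure. When it requests an entry that has not yet been read, mark the entry and read it. As soon as a line has received $\ell$ requests, read all its remaining entries without marking them. At most $m/\ell\le\ell$ rows, and as many columns, are completed in this way. The number of entries read is at most $m+2\ell p\le3\ell p$. □

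**3. Lower bounds by thresholding the pattern.**

3.1. *Detection of a spike.* We begin with an oracle calculation, in which the pattern is fixed in advance. It is the usual second moment computation for spiked models (see, e.g., [19]), restricted to a pattern. It is not needed for Theorem 1, but it shows where the exponent comes from and why stars need separate treatment.

PROPOSITION 1. *Let $A$ be a fixed pattern with $m$ entries, at most $1/(2\tau)$ of them in any row, and suppose that $2\tau^2m<1$. Let $\Lambda$ be the likelihood ratio of $A\circ Y$. Then*
$$\mathbf E_0\Lambda^2\le\exp\Big(\sum_{k\ge1}\frac{(2\tau^2)^k\phi(2k)}{4k}\Big)\le(1-2\tau^2m)^{-1/2}.$$

PROOF. Let $(u',v')$ be an independent copy of $(u,v)$ and put $z=v\circ v'$. Then
$$\mathbf E_0\Lambda^2=\mathbf E\exp\Big(\tau\sum_iu_iu_i'(Az)_i\Big)=\mathbf E\prod_i\big(1-\tau^2(Az)_i^2\big)^{-1/2}\le\mathbf E e^{\tau^2|Az|^2},$$
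because $\tau|(Az)_i|\le1/2$. For a standard Gaussian vector $g$, the right-hand side equals
$$\mathbf E e^{\sqrt2\,\tau g^{\mathsf T}Az}\le\mathbf Ee^{\tau^2|A^{\mathsf T}g|^2}=\det(\mathrm{Id}-2\tau^2AA^{\mathsf T})^{-1/2}.$$
Expand the logarithm of the determinant and use $\phi(2k)\le2m^k$. □

So a fixed pattern without long rows reveals nothing if $m=\mathrm o(\tau^{-2})$. We now show that this remains true when the pattern depends on the data and may contain complete lines.

THEOREM 1. *Fix $\theta>0$, let $p\to\infty$ and suppose that $m=\mathrm o(p^2)$. Then, uniformly over procedures that read at most $m$ entries of $Y$, the total variation distance between the laws of the transcript under $P_0$ and $P_1$ tends to $0$.*

PROOF OF THEOREM 1. By conditioning on its own randomness, we may assume that the procedure is deterministic. Put $\ell=\lceil\sqrt{m+p}\rceil$, so that $\sqrt p\le\ell=\mathrm o(p)$. We replace the procedure by the one in Fact 1, which can only increase the distance.

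Let $A$ be the final pattern, $B$ the pattern of marked entries and $\mathcal F$ the $\sigma$-field of the transcript. Put $Z=A\circ Y$. Let $z_i$ be the $i$th row of $Z$, written as a column vector, and $d_i$ the number of entries read in that row. Probabilities and expectations are taken under $P_1$. All $\mathrm o(\cdot)$ terms are deterministic and depend only on $p$, $m$ and $\theta$.

The first part of the proof bounds the Kullback–Leibler divergence in terms of the posterior covariance of $v$. The second part bounds that covariance in operator norm.

**Divergence part of the proof.** Let $e_t$ be the $t$th position read, and $\mathcal F_t$ the $\sigma$-field of the first $t$ readings. The variable $G_{e_t}$ is standard Gaussian and independent of $(M,\mathcal F_{t-1})$. Hence, given $\mathcal F_{t-1}$, the law of $Y_{e_t}$ has density
$$f(y)=\mathbf E\big[\exp(yM_{e_t}-M_{e_t}^2/2)\mid\mathcal F_{t-1}\big]$$
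with respect to the standard Gaussian measure $\gamma$. The measure $\gamma$ is the conditional law of the same reading under $P_0$. By Bayes' formula, $(f'/f)(Y_{e_t})=\mathbf E[M_{e_t}\mid\mathcal F_t]$.

The logarithmic Sobolev inequality [15] states that $\int f\log f\,d\gamma\le\frac12\int(f')^2/f\,d\gamma$. Put $\widehat M=\mathbf E[M\mid\mathcal F]$. The chain rule and Jensen's inequality show that the divergence $D$ of the law of the transcript under $P_1$ from its law under $P_0$ satisfies
$$D\le\frac12\,\mathbf E\sum_t\mathbf E[M_{e_t}\mid\mathcal F_t]^2\le\frac12\,\mathbf E\sum_t\widehat M_{e_t}^2\le\frac12\,\mathbf E\|\widehat M\|_F^2.\tag{1}$$
This is a version of the familiar link between divergence and estimation error in Gaussian channels [16].

We now compute $\widehat M$. Each position is a function of the earlier values, and $v_j^2=1$. So the likelihood of the transcript given $(u,v)$ is proportional to
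$$\prod_i\exp\big(\sqrt\tau\,u_i\langle z_i,v\rangle-\tau d_iu_i^2/2\big).$$
Given $v$ and $\mathcal F$, the variable $u_i$ is therefore Gaussian with mean $\sqrt\tau\langle z_i,v\rangle/(1+\tau d_i)$. Integrating out $u$, we find that the posterior law of $v$ is proportional to $\exp(v^{\mathsf T}Jv/2)$, where
$$J=\sum_iw_iz_iz_i^{\mathsf T},\qquad w_i=\frac{\tau}{1+\tau d_i}.$$
Put $\Gamma=\mathbf E[vv^{\mathsf T}\mid\mathcal F]$. The $i$th row of $\widehat M$ is $w_i\Gamma z_i$, and so
$$\|\widehat M\|_F\le\tau\|\Gamma\|\,\|Z\|_F.\tag{2}$$

**Operator norm part of the proof.** Put $\kappa=1/(1+\theta)$. We claim that
$$P_1(\|\Gamma\|>2/\kappa)=\mathrm O(e^{-\sqrt p}).\tag{3}$$

We first deal with the complete lines. The singular values of an $a\times b$ standard Gaussian matrix with $a\ge b$ lie in $[\sqrt a-\sqrt b-t,\sqrt a+\sqrt b+t]$, except with probability $2e^{-t^2/2}$ ([7], Theorem II.13). There are at most $e^h$ sets of $\ell$ indices, where $h=\ell\log(ep/\ell)$, and $\sqrt p\le h=\mathrm o(p)$. Take $t=3\sqrt h$ and a union bound over such sets and pairs of such sets. Outside an event of probability $\mathrm O(e^{-\sqrt p})$, the following hold for all sets $R,H$ with at most $\ell$ elements:

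- $\|G_{R\cdot}\|\le(1+\mathrm o(1))\sqrt p$ and $\|G_{RH}\|=\mathrm o(\sqrt p)$;
- all singular values of $G_{\cdot H}$ equal $(1+\mathrm o(1))\sqrt p$;
- $|u_R|=\mathrm o(\sqrt p)$ and $|u|\le2\sqrt p$.

In particular, they hold for the random sets of Fact 1.

For the marked entries, apply Lemma A.1 in the Appendix with $s=\lceil\sqrt{\ell p}\rceil$. Outside another event of probability $\mathrm O(e^{-\sqrt p})$, we get $\|B\circ G\|=\mathrm o(\sqrt p)$. From now on we work outside both events.

A row $i\notin R$ has $d_i\le2\ell$. Hence
$$\|A\circ M\|^2\le\tau\sum_id_iu_i^2\le\theta|u_R|^2+2\tau\ell|u|^2=\mathrm o(p).$$

For $i\in R$ we have $d_i=p$, so $w_i=\kappa\tau$. These rows contribute to $J$ the positive semidefinite matrix $\kappa\tau Z_{R\cdot}^{\mathsf T}Z_{R\cdot}$, whose norm is at most
$$\kappa\theta+\mathrm o(1)=1-\kappa+\mathrm o(1).$$

Let $Z^\circ$ be $Z$ with the rows in $R$ set to zero, and let $\Pi$ be the diagonal projection onto the coordinates in $H$. Up to signs and padding by zeros, $Z^\circ-G\Pi$ is the sum of $G_{RH}$, a submatrix of $B\circ G$ and a submatrix of $A\circ M$. Its norm is thus $\mathrm o(\sqrt p)$. Moreover, $\tau\Pi G^{\mathsf T}G\Pi=\theta\Pi+\mathrm o(1)$ in operator norm, and $w_i=(1+\mathrm o(1))\tau$ for $i\notin R$. It follows that
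$$\Big\|\sum_{i\notin R}w_iz_iz_i^{\mathsf T}-\theta\Pi\Big\|=\mathrm o(1).$$

Consequently, for large $p$, the matrix $\widetilde J=J-\theta\Pi+(\kappa/4)\mathrm{Id}$ satisfies
$$0\prec\widetilde J\preceq(1-\kappa/2)\,\mathrm{Id}.$$
Adding a diagonal matrix to $J$ does not change the posterior law, because $v_j^2=1$. Lemma A.2 now gives $\Gamma\preceq\sum_{k\ge0}\widetilde J^k\preceq(2/\kappa)\mathrm{Id}$, which proves (3).

**End of the proof.** The event in (3) belongs to $\mathcal F$. On it we use Jensen's inequality to replace $\widehat M$ by $M$, for which $\|M\|_F^2=\theta|u|^2$. Off it we use (2). By (1) and the Cauchy–Schwarz inequality,
$$D\le\frac{2\tau^2}{\kappa^2}\,\mathbf E\|Z\|_F^2+\mathrm O\big(pe^{-\sqrt p/2}\big).$$
The expectation of $\|A\circ G\|_F^2$ is the expected number of readings. Hence
$$\mathbf E\|Z\|_F^2\le2\,\mathbf E\|A\circ G\|_F^2+2\,\mathbf E\|M\|_F^2\le6\ell p+2\theta p.$$
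Thus $D=\mathrm O(\ell/p)+\mathrm o(1)\to0$, and Pinsker's inequality completes the proof. □

3.2. *Cuts and eigenvalues.* We now transfer Theorem 1 to matrices with bounded entries.

THEOREM 2. *There are absolute constants $c,\varepsilon_0,N_0>0$ such that the following holds for $N\ge N_0$ and $0<\varepsilon\le\varepsilon_0$. A procedure that performs any one of the tasks below, with probability at least $2/3$ on every input, must read at least $c\min(N^2,\varepsilon^{-4})$ entries in the worst case:*

(i) *estimating the maximum cut of a graph on $N$ vertices to within $\varepsilon N^2$, from its adjacency matrix;*

(ii) *estimating the smallest eigenvalue of that adjacency matrix to within $\varepsilon N$;*

(iii) *estimating the operator norm, or the largest eigenvalue, of a symmetric $N\times N$ matrix with entries in $\{-1,0,1\}$ to within $\varepsilon N$.*

The theorem places no restriction on computing time or on the way the entries are chosen. It also shows that for $N\le\varepsilon^{-2}$, a fixed fraction of the whole matrix has to be read.

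PROOF OF THEOREM 2. Take $\theta=100$. By Theorem 1, there are $c_0>0$ and $p_0$ such that the total variation distance is at most $1/6$ whenever $p\ge p_0$ and $m\le c_0p^2$. Indeed, otherwise we could extract a sequence of counterexamples with $p\to\infty$ and $m/p^2\to0$.

Let $X_{ij}=\operatorname{sign}(Y_{ij})$, and put
$$\beta(X)=\max_{x,y\in\{-1,1\}^p}x^{\mathsf T}Xy\le p\|X\|.$$
Under $P_0$ the entries of $X$ are independent signs, so $\|X\|/\sqrt p\to2$ in probability [11].

Under $P_1$ we have $\beta(X)\ge S=\sum_{i,j}\operatorname{sign}(u_i)v_jX_{ij}$. Given $(u,v)$, the terms of $S$ are independent, with means $2\Phi(\sqrt\tau|u_i|)-1\in[0,\sqrt\tau|u_i|]$, where $\Phi$ is the standard normal distribution function. Therefore
$$\mathbf ES=\frac{2p^2}{\pi}\arctan\sqrt\tau\sim\frac{20}{\pi}p^{3/2},\qquad\operatorname{var}S\le(1+\theta)p^2.$$
With probability tending to $1$, we thus have
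$$\frac{\beta(X)}p\le\|X\|\le3\sqrt p\ \text{ under }P_0,\qquad\|X\|\ge\frac{\beta(X)}p\ge6\sqrt p\ \text{ under }P_1.\tag{4}$$

We now build a graph from $X$, using a doubling of vertices as in [2]. Put
$$p=\min\big(\lfloor N/8\rfloor,\lfloor(50\varepsilon)^{-2}\rfloor\big),\qquad b=\lfloor N/(8p)\rfloor,\qquad n=8pb\ge N/2.$$
Replace each row and each column of $X$ by a cluster of $4b$ vertices. Give each vertex $a$ two signs $(\sigma_a,\omega_a)$, so that each of the four combinations occurs $b$ times in each cluster.

For $a$ in the cluster of row $i$ and $a'$ in that of column $j$, put $W_{aa'}=W_{a'a}=\sigma_a\sigma_{a'}X_{ij}$. All other entries of $W$ are zero. Let $\omega^{(1)}$ and $\omega^{(2)}$ be the restrictions of $\omega$ to the row vertices and the column vertices, extended by zero. Define $T$ by
$$T+\mathrm{Id}=\tfrac12\big(\mathbf 1\mathbf 1^{\mathsf T}+\omega^{(1)}\omega^{(1)\mathsf T}+\omega^{(2)}\omega^{(2)\mathsf T}-W\big).$$
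Then $T$ is the adjacency matrix of a simple graph on $n$ vertices. Every entry of $T$ or $W$ is determined by at most one entry of $Y$.

The vectors $\mathbf 1,\omega^{(1)},\omega^{(2)}$ are mutually orthogonal and lie in the kernel of $W$. The nonzero eigenvalues of $W$ are $\pm4b$ times the nonzero singular values of $X$. Hence
$$\|W\|=\lambda_{\max}(W)=4b\|X\|,\qquad\lambda_{\min}(T)=-1-2b\|X\|.$$

The cut defined by $z\in\{-1,1\}^n$ has size
$$\tfrac18\big(n^2-\langle\mathbf 1,z\rangle^2-\langle\omega^{(1)},z\rangle^2-\langle\omega^{(2)},z\rangle^2+z^{\mathsf T}Wz\big).$$
We have $z^{\mathsf T}Wz=2(4b)^2x^{\mathsf T}Xy$, where $x,y\in[-1,1]^p$ are the averages of $\sigma_az_a$ over the clusters. Every pair of sign vectors $x,y$ is obtained by taking $\sigma_az_a$ constant on clusters, and the three squares then vanish. So the maximum cut equals
$$n^2/8+4b^2\beta(X).$$
Adding $N-n$ isolated vertices changes none of these quantities.

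By (4), the values of the maximum cut under the two hypotheses are separated by a gap of at least
$$12b^2p^{3/2}=\frac{3n^2}{16\sqrt p}\ge\frac{150}{64}\,\varepsilon N^2>2\varepsilon N^2.$$
For the eigenvalues the gap is at least $6b\sqrt p=3n/(4\sqrt p)>2\varepsilon N$. Comparing an estimate with the midpoint of the gap gives a test whose rejection probabilities under $P_1$ and $P_0$ differ by at least $1/3-\mathrm o(1)$. If $N_0$ is large and $\varepsilon_0$ small, then $p\ge p_0$ and this difference exceeds $1/6$. The procedure must therefore read more than $c_0p^2$ entries. □

3.3. *Sharpness.* We now show that sampling vertices attains the bound for the maximum cut. The argument is no longer for general constraint satisfaction problems, so we give it in that form.

An *instance* of arity $r$ with $N$ variables and $L$ labels is a function $\Psi:([N]\times[L])^r\to[-1,1]$ that vanishes whenever two of its $r$ variables coincide. Its value is
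$$\operatorname{val}(\Psi)=N^{-r}\max_{x\in[L]^N}\sum_{a_1,\dots,a_r}\Psi\big((a_1,x_{a_1}),\dots,(a_r,x_{a_r})\big).$$
For a graph with adjacency matrix $T$, the choice $\Psi((a,x),(a',x'))=\frac12T_{aa'}1_{x\ne x'}$ gives the maximum cut divided by $N^2$.

THEOREM 3. *Draw $a_1,\dots,a_q$ independently and uniformly from $[N]$. Let $\Psi_q$ be the induced instance with $q$ variables, in which variable $s$ plays the role of $a_s$. Then*
$$\mathbf E|\operatorname{val}(\Psi_q)-\operatorname{val}(\Psi)|\le C/\sqrt q,$$
*where $C$ depends only on $r$ and $L$.*

The proof replaces the sampled variables one at a time, in the manner of Lindeberg. A different hybrid argument for this problem appears in [17]. Each of our steps uses symmetrization and the one-variable step of the vector contraction inequality [18]. The random signs created at each step stay in the system until the end, where they largely cancel.

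PROOF OF THEOREM 3. Below, $C$ may change from line to line. Changing one $a_s$ changes $\operatorname{val}(\Psi_q)$ by at most $2r/q$, so its variance is at most $C/q$ by the Efron–Stein inequality. Restricting an optimal assignment to the sample gives $\mathbf E\operatorname{val}(\Psi_q)\ge\operatorname{val}(\Psi)-r^2/q$. It remains to bound this expectation from above.

For $\mu\in\mathbb R^{[N]\times[L]}$, put $Q(\mu)=\langle\Psi,\mu^{\otimes r}\rangle$ and $h_\mu=\nabla Q(\mu)$. For a compact set $\mathcal C$, put $F(\mathcal C)=\max_{\mathcal C}Q$. With $\delta_{a,x}$ denoting the coordinate vectors, let
$$\mathcal D_a=\{\delta_{a,x}:x\in[L]\},\qquad\mathcal K=\Big\{\nu\ge0:\sum_x\nu(a,x)=1/N\text{ for all }a\Big\}.$$
Since $Q$ is affine in each block $\mu(a,\cdot)$, we have $\operatorname{val}(\Psi)=F(\mathcal K)$. Also $\operatorname{val}(\Psi_q)=F(q^{-1}\sum_s\mathcal D_{a_s})$, where the sum is a Minkowski sum.

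**One replacement.** Let $a$ be uniform on $[N]$, and let $\zeta=\sum_x\xi_x\delta_{a,x}$ with independent random signs $\xi_x$. We claim that if $\|\mu\|_1\le1+2L$ on $\mathcal C$, then
$$\mathbf EF(\mathcal C+q^{-1}\mathcal D_a)\le\mathbf EF\big(\mathcal C+q^{-1}(\mathcal K+2\zeta)\big)+C/q^2.\tag{5}$$
We use twice the bound
$$|Q(\mu+\rho)-Q(\mu)-\langle h_\mu,\rho\rangle|\le C/q^2,\tag{6}$$
valid for $\mu\in\mathcal C$ and $\|\rho\|_1\le(1+2L)/q$.

Put $\psi_\mu(a)=\max_xh_\mu(a,x)$. Its mean over $a$ is $\bar\psi_\mu=\max_{\nu\in\mathcal K}\langle h_\mu,\nu\rangle$. Put $g(\mu)=Q(\mu)+\bar\psi_\mu/q$, and let $a'$ be an independent copy of $a$. By (6) and Jensen's inequality, the left-hand side of (5) is at most $C/q^2$ plus
$$\mathbf E\max_\mu\Big[g(\mu)+\frac{\psi_\mu(a)-\psi_\mu(a')}q\Big]\le\frac12\,\mathbf E\Big(\max_\mu\Big[g(\mu)+\frac2q\psi_\mu(a)\Big]+\max_\mu\Big[g(\mu)-\frac2q\psi_\mu(a)\Big]\Big).$$
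Fix $a$, and let $\mu$ and $\mu'$ attain the last two maxima. By Jensen's inequality,
$$\psi_\mu(a)-\psi_{\mu'}(a)\le\max_x|h_\mu(a,x)-h_{\mu'}(a,x)|\le\mathbf E_\xi|\langle h_\mu-h_{\mu'},\zeta\rangle|.$$
For each $\zeta$, the quantity $g(\mu)+g(\mu')+\frac2q|\langle h_\mu-h_{\mu'},\zeta\rangle|$ is at most the sum of the maxima over $\mathcal C$ of $g+\frac2q\langle h,\zeta\rangle$ and of $g-\frac2q\langle h,\zeta\rangle$. Since $\zeta$ is symmetric, the preceding expectation is at most
$$\mathbf E\max_\mu\Big[g(\mu)+\frac2q\langle h_\mu,\zeta\rangle\Big]=\mathbf E\max_{\mu\in\mathcal C,\,\nu\in\mathcal K}\Big[Q(\mu)+\Big\langle h_\mu,\frac{\nu+2\zeta}q\Big\rangle\Big].$$
A second use of (6) proves (5).

**All replacements.** Apply (5) to $a_1,\dots,a_q$ in turn, each time conditioning on the other $q-1$ summands. Their sum satisfies the required $\ell_1$ bound. Since $\mathcal K$ is convex, we obtain
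$$\mathbf E\operatorname{val}(\Psi_q)\le\mathbf EF(\mathcal K+\rho)+C/q,\qquad\rho=\frac2q\sum_{s=1}^q\zeta_s.$$

For $\nu\in\mathcal K$, expand $Q(\nu+\rho)-Q(\nu)$ into $2^r-1$ terms. Consider a term with $j\ge1$ factors $\rho$. As $0\le\nu\le1/N$, its absolute value is at most $N^{j-r}\sum_V|\langle V,\rho^{\otimes j}\rangle|$. Here $V$ runs over $(NL)^{r-j}$ slices of $\Psi$, and the bound does not depend on $\nu$.

Given $a_1,\dots,a_q$, each $\langle V,\rho^{\otimes j}\rangle$ is $(2/q)^j$ times a sum, over all $j$-tuples of the $qL$ signs, of their product with a coefficient in $[-1,1]$. Its second moment is therefore at most
$$(2/q)^{2j}\,\mathbf E(\xi_1+\dots+\xi_{qL})^{2j}\le Cq^{-j}.$$
Thus $\mathbf EF(\mathcal K+\rho)\le F(\mathcal K)+C/\sqrt q$, which completes the proof. □

COROLLARY 1. *For $N\ge N_0$ and $\varepsilon\le\varepsilon_0$, the number of entries needed to estimate the maximum cut to within $\varepsilon N^2$, with probability $2/3$, is of order exactly $\min(N^2,\varepsilon^{-4})$. The number of vertices needed is of order exactly $\min(N,\varepsilon^{-2})$. Both are attained without adaptivity.*

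PROOF. For the upper bounds, either read the whole graph or apply Theorem 3 and Markov's inequality with $q$ of order $\varepsilon^{-2}$. The lower bounds follow from Theorem 2, since a procedure confined to $q$ vertices reads at most $q^2$ entries. □

In particular, the rate $q^{-1/2}$ in Theorem 3 cannot be improved, even for $r=L=2$.

3.4. *Discussion.*

3.4.1. *Eigenvalues.* Theorem 2 and the upper bound in [22] show that the number of entries needed for eigenvalue estimation is $\min(N^2,\varepsilon^{-4})$, up to powers of $\log(1/\varepsilon)$. We do not determine whether any such factor is necessary.

3.4.2. *The null hypothesis.* Our hard instances are built from a random matrix of dimension at most about $\varepsilon^{-2}$. This is enough for estimation, and it is what makes complete lines affordable in Fact 1. We do not prove the same adaptive bound for distinguishing a planted graph from a uniformly random one when $N$ is much larger than $\varepsilon^{-2}$.

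**4. Conclusion.** The maximum cut of a dense graph can be estimated from order $\varepsilon^{-4}$ entries and from no fewer. Reading a random induced subgraph is therefore optimal up to a constant. Up to logarithmic factors, the same holds for extreme eigenvalues.

The reason adaptivity does not help can be seen in the pattern. Apart from its stars, a small pattern carries noise of negligible operator norm. The complete columns add an essentially diagonal term to the posterior interaction, and the complete rows add a term of norm at most $\theta/(1+\theta)+\mathrm o(1)$. As this is less than $1$ for every $\theta$, the posterior covariance stays bounded however strong the spike is.

## APPENDIX

**A.1. Noise on an adaptively chosen sparse pattern.** The first lemma plays the role that the oracle bound plays in [8], but the pattern may now depend on the noise. Splitting test vectors into large and small coordinates is an idea of Kahn and Szemerédi [10]; see also [9].

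LEMMA A.1. *Let $G$ be a $p\times p$ standard Gaussian matrix whose entries are read one at a time. Before each reading, one chooses an unread position and decides whether to mark it, using only earlier values and variables independent of $G$. Suppose that no line ever has more than $\ell$ marked entries, and let $B$ be their pattern. Then, for every integer $1\le s\le p$, with probability at least $1-2e^{-s}$,*
$$\|B\circ G\|\le C\Big(\sqrt{s\log(ep/s)}+\sqrt{p\ell/s}\Big),$$
*where $C$ is an absolute constant.*

PROOF. Let $(c_{ij})$ be a fixed array with $\sum B_{ij}c_{ij}^2\le V$ surely. The process $\exp(\lambda\sum c_{ij}G_{ij}-\lambda^2\sum c_{ij}^2/2)$, with both sums over the marked entries read so far, is a martingale. Hence
$$P\Big(\sum B_{ij}c_{ij}G_{ij}>t\Big)\le e^{-t^2/(2V)}.\tag{7}$$

The unit sphere of $\mathbb R^d$ has a $1/4$-net with at most $9^d$ points. The norm of a $d\times d$ matrix is at most twice the maximum of its bilinear form over pairs of net points.

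Apply (7) with $V=1$ to the nets of all $s\times s$ submatrices, which together involve at most $(9ep/s)^{2s}$ pairs. Except with probability $e^{-s}$, every $s\times s$ submatrix of $B\circ G$ has norm at most $C\sqrt{s\log(ep/s)}$.

Now let $x,y$ belong to the net of the sphere of $\mathbb R^p$. Let $\bar x,\bar y$ be obtained by hard thresholding, keeping the coordinates larger than $s^{-1/2}$ in absolute value. Each has fewer than $s$ nonzero coordinates, so $\bar x^{\mathsf T}(B\circ G)\bar y$ is controlled by the preceding bound. The remaining coefficients are
$$c_{ij}=x_iy_j-\bar x_i\bar y_j=(x_i-\bar x_i)y_j+\bar x_i(y_j-\bar y_j).$$
The two terms have disjoint supports. Each line of $B$ has at most $\ell$ entries, so $\sum B_{ij}c_{ij}^2\le2\ell/s$. By (7) and a union bound over $81^p$ pairs, all the corresponding sums are at most $C\sqrt{p\ell/s}$, except with probability $e^{-p}\le e^{-s}$. □

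**A.2. A covariance bound by a series of walks.** The second lemma is known, and the argument is that of Bauerschmidt and Bodineau [4]. We include it for completeness.

LEMMA A.2. *Suppose that $0\prec J\prec\mathrm{Id}$, and let $v\in\{-1,1\}^p$ have law proportional to $\exp(v^{\mathsf T}Jv/2)$. Then*
$$\mathbf Evv^{\mathsf T}\preceq(\mathrm{Id}-J)^{-1}=\sum_{k\ge0}J^k.$$

PROOF. Put $\Gamma=\mathbf Evv^{\mathsf T}$, and note that $\mathbf Ev=0$ by symmetry. Let $g$ be an independent standard Gaussian vector. The density of $J^{1/2}v+g$ is proportional to $e^{-U}$, where
$$U(y)=\frac{|y|^2}2-\sum_j\log\cosh\big((J^{1/2}y)_j\big),\qquad\nabla^2U\succeq\mathrm{Id}-J.$$
By the Brascamp–Lieb inequality [6], a density $e^{-U}$ with $\nabla^2U\succeq S\succ0$ has covariance at most $S^{-1}$. Hence
$$J^{1/2}\Gamma J^{1/2}\preceq(\mathrm{Id}-J)^{-1}-\mathrm{Id}=J^{1/2}(\mathrm{Id}-J)^{-1}J^{1/2}.$$
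Since $J$ is invertible, the result follows. □
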